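# The AH conjecture is false: topological full groups without comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Matui's AH conjecture. Both of its exactness assertions fail for free minimal Cantor actions of finitely generated free groups. More generally, every countable group is the quotient of the topological full group of a minimal principal groupoid by its alternating subgroup. The full group can have the rational homology of any countable connected CW complex, even when the groupoid homology vanishes in all positive degrees. We also prove a replacement that needs no comparison hypothesis.

## 1. Introduction

All groupoids are second countable, Hausdorff and ample. Let $G$ have compact unit space. Its topological full group $\mathsf F(G)$ consists of the compact open bisections with full source and range. The index map $I:\mathsf F(G)\to H_1(G)$ sends $\sigma$ to $[1_\sigma]$. We use four normal subgroups:

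- $\mathsf D(G)$, the commutator subgroup;
- $\mathsf K(G)=\ker I$;
- $\mathsf S(G)$, generated by transpositions of disjoint compact open sets;
- $\mathsf A(G)$, generated by 3-cycles of disjoint compact open sets.

Suppose that $G$ is minimal and effective, with Cantor unit space. Nekrashevych [N] proved that $\mathsf A(G)$ is simple and lies in every nontrivial normal subgroup of $\mathsf F(G)$. He asked when $\mathsf A(G)=\mathsf D(G)$ and when $\mathsf S(G)=\mathsf K(G)$. Matui's **AH conjecture** [M3, Conjecture 2.9] asserts that for every such $G$ there is an exact sequence
$$H_0(G)\otimes\mathbb Z/2\longrightarrow \mathsf F(G)_{\rm ab}\xrightarrow{\ I\ }H_1(G)\longrightarrow0 .$$

### Previous results

Matui proved the conjecture for principal almost finite groupoids and for products of shifts of finite type. He also proved that $\mathsf D(G)$ is simple when $G$ is almost finite or purely infinite [M1, M2, M3].

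Li [L] proved the conjecture for all minimal groupoids with comparison. Under that hypothesis he identified $H_*(\mathsf F(G))$ with the homology of an infinite loop space. He deduced that $H_*(\mathsf F(G);\mathbb Q)$ is the free graded-commutative algebra on $H_{>0}(G;\mathbb Q)$.

Comparison is now known for Cantor actions of amenable groups, by Glasner–Liu [GL]. It is also known for minimal topologically amenable groupoids, by Elek–Timár [ET] in the principal case and Liu–Ma–Wu [LMW] in general. In the other direction, Boldrini–Prasad [BP] constructed topologically free minimal actions of $\mathbb F_\infty$ without comparison. To my knowledge, the general AH conjecture has remained open, and no minimal effective example with $\mathsf A(G)\ne\mathsf D(G)$ was known.

### New results

**Theorem A.** *Let $Y$ be a countable connected CW complex and let $d\in\{0,1,\dots,\infty\}$. There is a minimal principal groupoid $G$, with Cantor unit space and an invariant probability measure, such that:*

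1. *$H_1(G)$ is free abelian of rank $d$, $H_k(G)=0$ for $k\ge2$, and the index map is zero;*
2. *$\mathsf S(G)=\mathsf A(G)$ and $\mathsf F(G)/\mathsf A(G)\cong\pi_1(Y)$;*
3. *$H_*(\mathsf F(G);\mathbb Q)\cong H_*(Y;\mathbb Q)$.*

For $Y=S^1$ and $d=1$, the map $\mathsf F(G)_{\rm ab}\to H_1(G)$ is the zero map $\mathbb Z\to\mathbb Z$. The AH sequence is then exact at neither place.

By (2), the largest proper quotient of $\mathsf F(G)$ can be any countable group, and both of Nekrashevych's equalities can fail. For $d=0$, the base component of Li's infinite loop space is rationally acyclic [L, §6.1]. So his homology isomorphism can fail in any prescribed positive degree.

**Theorem B.** *Below, $G$ denotes the transformation groupoid of the action.*

1. *Let $n\ge2$ and let $Y$ be a finite connected CW complex. There is a free minimal Cantor action of $\mathbb F_n$ with a homomorphism $\mathsf F(G)\to\pi_1(Y)$ that maps $\mathsf K(G)$ onto $\pi_1(Y)$, and such that $H_*(Y;\mathbb Q)$ is a direct summand of $H_*(\mathsf F(G);\mathbb Q)$.*
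2. *For every $n\ge3$ there is a free minimal Cantor action of $\mathbb F_n$ whose index map is not surjective.*

*All these actions preserve a probability measure.*

Take $n=2$ and $Y=S^1\vee S^1$. The kernel of $I$ on $\mathsf F(G)_{\rm ab}$ maps onto $\mathbb Z^2$, so the AH conjecture fails. By Li's theorem, this free minimal action of $\mathbb F_2$ does not have comparison. This disproves the conjecture, recorded in the introduction of [L], that all free minimal Cantor actions have comparison. Moreover, $\mathsf D(G)$ maps onto $[\mathbb F_2,\mathbb F_2]\cong\mathbb F_\infty$, and hence onto every countable group.

A statement valid for all groupoids is obtained by using only *nonnegative* chains. Pushforward along the structure maps of the nerve makes $C_c(G^{(\bullet)},\mathbb N)$ a simplicial set, where $\mathbb N=\{0,1,\dots\}$. Let $C^+(G)$ be the component of the vertex $1_{G^{(0)}}$.

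**Theorem C.** *For every groupoid $G$ with compact unit space,*
$$\mathsf F(G)/\mathsf S(G)\cong\pi_1C^+(G),\qquad H_*(\mathsf F(G);\mathbb Q)\cong H_*(C^+(G);\mathbb Q).$$
*The index map is induced on $\pi_1$ by the inclusion $C^+(G)\subset C_c(G^{(\bullet)},\mathbb Z)$.*

### Method

For the groupoid of a forest, we compute these invariants from a poset of integer flows. We build forests by elementary moves that preserve the homotopy type of each component of this poset. The starting data are systems of linear inequalities, and their homotopy type can be arbitrary.

Move 1 below is a homotopical version of the resolution of separated graphs by Ara–Exel [AE]. It is also related to round elimination [B+], and to Marks's theorem on disjoint complete sections [Ma], which suggested that counterexamples should exist. Enlarging an object while preserving a given part of it follows Wehrung's approach to type monoids [We]. The inequalities in §6 describe Petri nets; for a related realization of polyhedra by concurrent systems, see [FKL].

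### Conventions on posets

The space $|P|$ of a poset is the realization of its nerve. We use two standard facts [Q, §1].

- Pointwise comparable order-preserving maps are homotopic.
- (Fibre lemma.) An order-preserving map $f:P\to P'$ is a homotopy equivalence if all $f^{-1}(P'_{\le b})$ are contractible, or if all $f^{-1}(P'_{\ge b})$ are.

Call an order embedding **good** if it is a homotopy equivalence onto a union of components. Composites of good embeddings are good. So is the embedding of the first term into the union of a sequence of good embeddings. We write $P_0$ for the component of a distinguished element $0$.

## 2. Counting functions and Theorem C

Let $Z$ be locally compact, totally disconnected and Hausdorff. For a local homeomorphism $\theta:W\to Z$ with $W$ compact Hausdorff, put $\#\theta(z)=|\theta^{-1}(z)|$.

**Lemma 2.1.** *The functions $\#\theta$ are exactly the elements of $C_c(Z,\mathbb N)$. We have $\#\theta=\#\theta'$ if and only if $\theta'=\theta\varphi$ for a homeomorphism $\varphi$. The group of homeomorphisms $\varphi$ with $\theta\varphi=\theta$ is locally finite, and is generated by involutions that exchange two disjoint clopen sets and fix everything else.*

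*Proof.* The map $\theta$ is a finite covering of its compact open image, and is trivial over each set of a finite clopen partition. So $W$ is homeomorphic over $Z$ to $\{(z,i):1\le i\le\#\theta(z)\}$. This model exists for every element of $C_c(Z,\mathbb N)$. Its automorphism group over $Z$ is the finite product $\prod_k C(\{\#\theta=k\},\mathrm{Sym}(k))$. ∎

**Lemma 2.2.** *Let a group $\Phi$ act on a contractible simplicial set $\mathcal E$ with locally finite vertex stabilizers. Let $\Phi_0$ be the subgroup they generate. Then $\pi_1(\mathcal E/\Phi)\cong\Phi/\Phi_0$ and $H_*(\mathcal E/\Phi;\mathbb Q)\cong H_*(\Phi;\mathbb Q)$.*

*Proof.* The first assertion is Armstrong's theorem [A]. Indeed, coverings of $\mathcal E/\Phi$ correspond to equivariant coverings of $\mathcal E$ in which stabilizers act trivially on fibres, that is, to $\Phi/\Phi_0$-sets.

The rational chains of $\mathcal E$ resolve $\mathbb Q$ by permutation modules with locally finite stabilizers. These modules have no higher homology, by Shapiro's lemma. So their coinvariants compute $H_*(\Phi;\mathbb Q)$. ∎

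**Proof of Theorem C.** Let $X=G^{(0)}$, and let $M$ be the set of continuous sections $t:X\to G$ of the source map. View $\mathsf F(G)$ as a subset of $M$. It acts on $M$ by $(t\sigma)(x)=t(r\sigma(x))\,\sigma(x)$, and hence on the contractible simplicial set $\mathcal E_n=M^{n+1}$.

Send $(t_0,\dots,t_n)$ to the counting function of the local homeomorphism
$$\theta:X\to G^{(n)},\qquad \theta(x)=\big(t_0(x)t_1(x)^{-1},\dots,t_{n-1}(x)t_n(x)^{-1}\big),$$
where $\theta=rt_0$ if $n=0$. This is an invariant simplicial map $\mathcal E\to C^+(G)$.

If two tuples have the same image, then $\theta'=\theta\varphi$ by Lemma 2.1. The formula $\sigma(x)=t_0(\varphi x)^{-1}t_0'(x)$ defines $\sigma\in\mathsf F(G)$ with $t_i'=t_i\sigma$ for all $i$. So $\mathcal E/\mathsf F(G)\to C^+(G)$ is injective.

Suppose that a simplex $\#\theta$ has $i$th vertex $\#(rt)$ with $t\in M$. By Lemma 2.1 we may assume that $\theta$ has domain $X$ and $i$th vertex $rt$. Composing $t$ with the arrows of $\theta$ gives a tuple mapping to $\#\theta$. Hence the image is the whole component, and $\mathcal E/\mathsf F(G)\cong C^+(G)$.

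The formula for $\sigma$ identifies the stabilizer of $t$ with the group in Lemma 2.1 for $\theta=rt$. So it is locally finite and generated by transpositions. Conversely, the transposition along a bisection $\gamma$ fixes the section that equals $\gamma$ on $s(\gamma)$ and is trivial elsewhere. Lemma 2.2 now gives both isomorphisms.

Finally, $\sigma$ corresponds to the loop $1_\sigma$. Its class in $\pi_1C_c(G^{(\bullet)},\mathbb Z)=H_1(G)$ is $I(\sigma)$. ∎

## 3. Forests and flows

A *graph* $\Gamma$ consists of the following data:

- second countable, locally compact, totally disconnected Hausdorff spaces $X$ of vertices and $E=E^+\sqcup E^-$ of half-edges;
- a local homeomorphism $o:E\to X$;
- a continuous involution $e\mapsto\bar e$ exchanging $E^+$ and $E^-$.

The edge $\{e,\bar e\}$ joins $o(e)$ to $o(\bar e)$. Reduced paths, topologized as finite sequences of half-edges, form a Hausdorff ample groupoid. It is principal when $\Gamma$ is a forest.

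Fix a forest $\Gamma$ and a compact open set $U\subset X$ meeting every tree. Let $G$ be the reduction of the path groupoid to $U$. The **flow poset** $P(\Gamma)$ is the set of $g\in C_c(E,\mathbb Z)$ such that
$$g(e)+g(\bar e)\ge0\quad(e\in E),\qquad \sum_{o(e)=x}g(e)\le1_U(x)\quad(x\in X),$$
ordered pointwise. Let $Z(\Gamma)$ be the group of those $g$ for which all the left-hand sides vanish. It acts freely on $|P(\Gamma)|$ by translation.

**Proposition 3.1.** *Write $P_0=P(\Gamma)_0$ and $\Lambda=Z(\Gamma)\cap P_0$.*

1. *$H_1(G)\cong Z(\Gamma)$ and $H_k(G)=0$ for $k\ge2$. The image of the index map is $\Lambda$.*
2. *$\pi_1(|P_0|/\Lambda)\cong\mathsf F(G)/\mathsf S(G)$, and the subgroup $\pi_1|P_0|$ corresponds to $\mathsf K(G)/\mathsf S(G)$.*
3. *$H_*(\mathsf F(G);\mathbb Q)\cong H_*(|P_0|/\Lambda;\mathbb Q)$.*

*Proof.* **Placements.** A *placement* $t$ assigns to each $x\in U$ a vertex or an edge of the tree containing $x$. We require that the geodesic from $x$ to $t(x)$, ending at the midpoint if $t(x)$ is an edge, depend continuously on $x$. Put $t\le t'$ if $t(x)$ is a face of $t'(x)$ for all $x$. Call this poset $\mathcal T$. The group $\mathsf F(G)$ consists of the placements that are bijections of $U$, and it acts on $\mathcal T$ by precomposition.

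For $k\in\frac12\mathbb N$, truncating all geodesics at length $k$ defines an order-preserving map $\rho_k:\mathcal T\to\mathcal T$. For integers $k$ we have $\rho_k\le\rho_{k+1/2}\ge\rho_{k+1}$. The map $\rho_0$ is constant, and each finite subset of $\mathcal T$ is fixed by $\rho_k$ for large $k$. Thus $\mathcal T$ is contractible.

Let $g_t(e)$ be the net number of geodesics of $t$ that traverse $e$ from $o(e)$ towards the midpoint. Then $g_t\in C_c(E,\mathbb Z)$, and
$$\#t(x)=1_U(x)-\sum_{o(e)=x}g_t(e),\qquad \#t(\{e,\bar e\})=g_t(e)+g_t(\bar e).\tag{1}$$
So $t\mapsto g_t$ is an order-preserving map $\mathcal T\to P_0$. It satisfies $g_{t\sigma}=g_t+g_\sigma$ for $\sigma\in\mathsf F(G)$.

**Homology.** Let $\hat G$ be the whole path groupoid. The augmented chain complexes of the trees give an exact sequence
$$0\to C_c(\hat G\times_XE^+,\mathbb Z)\to C_c(\hat G,\mathbb Z)\to C_c(X,\mathbb Z)\to0 .$$
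The first two terms are direct sums of modules $C_c(\hat G,\mathbb Z)1_A$ with $A\subset X$ compact open, so they are projective.

Groupoid homology is $\operatorname{Tor}_*^{C_c(\hat G,\mathbb Z)}(C_c(X,\mathbb Z),C_c(X,\mathbb Z))$ [L, §2.3.3]. It is therefore the homology of $C_c(E^+,\mathbb Z)\to C_c(X,\mathbb Z)$, whose kernel is $Z(\Gamma)$. Reduction to a compact open set meeting every orbit does not change homology [M1, §3]. The comparison map from the bar resolution sends an arrow to its geodesic. Hence $I(\sigma)=g_\sigma$, up to an overall sign convention.

**The quotient.** A chain $t_0\le\dots\le t_n$ defines a local homeomorphism from $U$ to the space of weakly increasing $(n+1)$-tuples of cells,
$$C_n=X\sqcup E^+\sqcup(E\times\{1,\dots,n\}).$$
Here $(e,j)$ is the tuple that jumps from $o(e)$ to $\{e,\bar e\}$ at step $j$. With $g_j=g_{t_j}$, the counting function on the three pieces is
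$$1_U(x)-\sum_{o(e)=x}g_n(e),\qquad g_0(e)+g_0(\bar e),\qquad g_j(e)-g_{j-1}(e).\tag{2}$$

By Lemma 2.1, two chains with the same flows satisfy $t_j'=t_j\sigma$ for a homeomorphism $\sigma$ of $U$. The path from $x$ through $t_0'(x)=t_0(\sigma x)$ to $\sigma x$ is continuous in $x$, so $\sigma\in\mathsf F(G)$. Also $g_\sigma=0$, so $\sigma\in\mathsf K(G)$.

Conversely, let $g_0\le\dots\le g_n$ in $P(\Gamma)$, and suppose that $g_i=g_t$ for some $i$ and $t$. The function (2) is nonnegative, so it counts some $\theta:W\to C_n$. By (1), the $i$th coordinate of $\theta$ has counting function $\#t$. We may therefore assume that $W=U$ and that this coordinate is $t$. Then $\theta$ is a chain of placements with flows $g_0,\dots,g_n$.

It follows that $|\mathcal T|/\mathsf K(G)\cong|P_0|$. If $g_t\in Z(\Gamma)$, then $\#t=1_U$ by (1), so $t\in\mathsf F(G)$. Hence the image of $I$ is $\Lambda$, and $|\mathcal T|/\mathsf F(G)\cong|P_0|/\Lambda$.

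As in §2, the stabilizers of placements are locally finite and generate $\mathsf S(G)$. They lie in $\mathsf K(G)$, because $g_{t\sigma}=g_t+g_\sigma$. Apply Lemma 2.2 to $\mathsf F(G)$ and to $\mathsf K(G)$. ∎

## 4. Patterns and their limits

A **pattern** $\Sigma$ consists of the following data:

- a countable set $V$ of *vertices*, and a finitely supported nonzero *marking* $u:V\to\{0,1\}$;
- finitely many *ports* at each vertex, each positive or negative, where $o(h)$ denotes the vertex of the port $h$;
- a set of *links*, which are pairs of ports of opposite sign, such that each port lies in a finite nonzero number of links;
- positive *weights* $\mu$ on vertices and links, with $\sum_{l\ni h}\mu(l)=\mu(o(h))$ for every port $h$.

Let $P(\Sigma)$ be the poset of finitely supported integer functions $g$ on the ports such that
$$g(h)+g(k)\ge0\ \text{ for all links }\{h,k\},\qquad\sum_{o(h)=v}g(h)\le u(v)\ \text{ for all }v.$$
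Let $Z(\Sigma)$ be the group on which all the left-hand sides vanish. Put $m=\sum_v\mu(v)u(v)$. The weight condition gives
$$\sum_v\mu(v)\Big(u(v)-\sum_{o(h)=v}g(h)\Big)+\sum_{l=\{h,k\}}\mu(l)\big(g(h)+g(k)\big)=m.\tag{3}$$
For $g\in P(\Sigma)$ every summand is nonnegative, and hence at most $m$.

We pass from $\Sigma$ to a new pattern $\Sigma'$ in two ways.

- A **splitting** comes with finite-to-one surjections $\Sigma'\to\Sigma$ on vertices, ports and links. These respect incidence, signs and markings, are bijective on the ports at each vertex, and push weights forward to weights.
- An **enlargement** adds unmarked vertices, new ports (possibly at old vertices), and links between new ports. Each old object is regarded as its own lift.

Pullback, or extension by zero, gives an order embedding $P(\Sigma)\subset P(\Sigma')$ and an inclusion $Z(\Sigma)\subset Z(\Sigma')$.

Consider a sequence $\Sigma_0,\Sigma_1,\dots$ of such steps. A *thread* is a sequence of successive lifts, starting at the stage where its first term is created. Let $X$ and $E$ be the spaces of threads of vertices and of ports. The threads through a vertex $v$ or a port $h$ form a nonempty compact open cylinder $[v]$ or $[h]$. The map $o$ takes $[h]$ homeomorphically onto $[o(h)]$. Let $U$ be the set of marked threads.

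We impose the following condition.

**(R)** For each port $h$ of each $\Sigma_n$, there is a later stage at which, for every lift $h'$ of $h$, all links at $h'$ lie over a single link of $\Sigma_n$.

**Lemma 4.1.** *Under* (R), *the threads of links make $(X,E)$ a graph $\Gamma$. The vertex weights define an invariant measure on $X$. Moreover, $P(\Gamma)=\bigcup_nP(\Sigma_n)$ and $Z(\Gamma)=\bigcup_nZ(\Sigma_n)$.*

*Proof.* The links at the terms of a thread $e\in E$ form an inverse system of nonempty finite sets. So $e$ lies in a thread of links. By (R), this thread is unique and depends continuously on $e$. Its other end is $\bar e$.

Give $[v]$ measure $\mu(v)$, and pull this measure back to $E$ along $o$. Let $l=\{h,k\}$ be a link. By (R) and the weight condition, the half-edges in $[h]$ whose link lies over $l$ have measure $\mu(l)$. The same holds in $[k]$. Such sets form a basis, so the involution preserves the measure.

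Each $g\in C_c(E,\mathbb Z)$ comes from some stage. Every vertex and link of that stage extends to a thread. So $g$ satisfies the inequalities, or the equations, for $\Gamma$ exactly when it satisfies them at that stage. ∎

## 5. Four moves

**Move 1 (resolve a port).** Let $h$ be a port at $v$, with links $l_1,\dots,l_q$. Replace $v$ by copies $v^1,\dots,v^q$, each with a copy of every port at $v$. Take all lifts of all links, except that $h^i$ occurs only in lifts of $l_i$.

Put $\mu(v^i)=\mu(l_i)$. A lift of a link $l$ gets weight $\mu(l)$, multiplied by $\mu(l_j)/\mu(v)$ for each of its ends of the form $k^j$ with $k\ne h$.

**Move 2 (twist).** Let $V_1,\dots,V_p$ be disjoint finite sets of vertices. At each of their vertices $v$, choose two distinct ports $a_v$ and $b_v$. Call a link $\{b_v,a_w\}$ *straight* if $v\in V_i$ and $w\in V_{i+1}$ with $i<p$. Call it *twisted* if $v\in V_p$ and $w\in V_1$.

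Replace each of these vertices by three copies. A straight link has the lifts $\{b_v^\epsilon,a_w^\epsilon\}$. A twisted link has the lifts $\{b_v^\epsilon,a_w^\delta\}$ with $\epsilon\neq\delta$. Every other link has all possible lifts. Divide each weight equally among its lifts.

**Move 3 (connect $v$ to $w$).** Choose $N$ with $N\mu(w)>\max(m,\mu(v))$. Add an unmarked vertex $f$ of weight $N\mu(w)-\mu(v)$. Add positive ports $h$ at $v$ and $h'$ at $f$, and negative ports $k_1,\dots,k_N$ at $w$. Add all links $\{h,k_i\}$ and $\{h',k_i\}$, with weights $\mu(v)/N$ and $\mu(f)/N$ respectively.

**Move 4 (halve $v$).** Add an unmarked vertex $f$ with two negative ports $k_1,k_2$. Add a positive port $h$ at $v$, linked to both. The new vertex and the new links have weight $\mu(v)/2$.

Moves 1 and 2 are splittings. Moves 3 and 4 are enlargements.

We need an observation, which we call the **sweep**. Suppose that integer variables are arranged in levels $1,\dots,q$, subject to inequalities of the form
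$$\text{(a variable of level }j+1)\ \le\ \text{(a variable of level }j)+\text{constant}.$$
Let $\xi$ and $\eta$ be solutions. Define $\phi_t$ to equal $\xi$ on levels $\le t$ and $\min(\xi,\eta)$ on levels $>t$. Define $\psi_t$ to equal $\eta$ on levels $\le t$ and $\min(\xi,\eta)$ on levels $>t$. These are solutions, because $\min(\xi,\eta)$ is a solution lying below both $\xi$ and $\eta$. Each step of the sequence
$$\xi=\phi_q,\ \dots,\ \phi_0=\psi_0,\ \dots,\ \psi_q=\eta$$
changes only one level, in a direction that does not depend on $\xi$ or $\eta$.

**Proposition 5.1.** *For each move, $P(\Sigma)\subset P(\Sigma')$ is good and $Z(\Sigma')=Z(\Sigma)$.*

*Proof.* **Move 1.** Let $g\in P(\Sigma')$. For each port $k\ne h$ at $v$, lower all the values $g(k^j)$ to their minimum. The result lies in $P(\Sigma')$, because the ports $k^j$ have the same neighbours.

Next raise all the values $g(h^i)$ to their maximum. The vertex inequalities still hold, because the other ports now contribute equally at all $v^i$. The result is constant on fibres, so it lies in $P(\Sigma)$.

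Both operations preserve order and fix $P(\Sigma)$. The first only lowers values and the second only raises them. So the inclusion is a homotopy equivalence.

If $z\in Z(\Sigma')$, then $z(k^j)$ is independent of $j$, since these ports have a common neighbour. The vertex equations then make $z(h^i)$ independent of $i$.

**Move 2.** First lower to their minimum the values on the three lifts of each port other than the $a_v$ and $b_v$. As before, this stays in $P(\Sigma')$.

For $v\in V_i$, put $\xi^\epsilon(a_v)=-g(a_v^\epsilon)$ at level $2i-1$, and $\xi^\epsilon(b_v)=g(b_v^\epsilon)$ at level $2i$. The vertex inequalities and the straight links say that $\xi^1,\xi^2,\xi^3$ solve one common system of the kind considered in the sweep. Their coordinatewise median $\eta$ also solves it, since the median is monotone and commutes with adding constants. Sweep the three vectors $\xi^\epsilon$ to $\eta$ simultaneously.

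During the sweep, each variable equals either its old value or the median of the three old values over the same port. In particular it equals one of those three values. So the inequalities are preserved for every link that has all possible lifts.

A twisted link imposes $\xi^\delta(a_w)\le\xi^\epsilon(b_v)$ for $\delta\neq\epsilon$. Thus each value at $b_v$ dominates two of the three values at $a_w$, and each value at $a_w$ is dominated by two of those at $b_v$. Hence, for all $\epsilon$ and $\delta$,
$$\eta(a_w)\le\xi^\epsilon(b_v),\qquad \xi^\delta(a_w)\le\eta(b_v),\qquad\eta(a_w)\le\eta(b_v).$$
So the twisted inequalities are preserved too.

In terms of $g$, each stage of the sweep is built from minima, maxima and medians over single fibres. It is therefore order-preserving. Consecutive stages are comparable, and the last is a retraction onto $P(\Sigma)$. So the inclusion is a homotopy equivalence.

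Let $z\in Z(\Sigma')$. It is constant over any port that lies in a link which is not straight, since any two lifts of such a port have a common neighbour. This covers the ports other than the $a_v,b_v$, and the ports $a_v$ with $v\in V_1$. Constancy passes from $a_v$ to $b_v$ by the vertex equation, and it passes along straight links. Induction on $i$ gives $z\in Z(\Sigma)$.

**Move 3.** Let $Q$ be the set of $g\in P(\Sigma')$ that are nonnegative on all new ports. Lowering these values to zero retracts $Q$ onto $P(\Sigma)$, so $P(\Sigma)\simeq Q$. The set $Q$ is upward closed. We show that it is also downward closed, and hence a union of components.

Let $g'\le g$ with $g\in Q$ and $g'\in P(\Sigma')$. The inequality at $f$ gives $g'(h')\le0$, so all $g'(k_i)\ge0$. Suppose that $g'(h)<0$ or $g'(h')<0$. Then $g(k_i)\ge g'(k_i)\ge1$ for all $i$. So the restriction of $g$ to $\Sigma$ has slack at least $N$ in the inequality at $w$. This contradicts (3), because $N\mu(w)>m$.

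If $z\in Z(\Sigma')$, then $z(h')=0$, and so $z$ vanishes on all new ports.

**Move 4.** For $g\in P(\Sigma')$, let $a=\min(g(k_1),g(k_2))$. Then $a\le0$ and $g(h)\ge-a\ge0$. The order-preserving operations
$$(g(h),g(k_1),g(k_2))\ \ge\ (g(h),a,a)\ \le\ (g(h),0,0)\ \ge\ (0,0,0)$$
stay in $P(\Sigma')$ and retract it onto $P(\Sigma)$. If $z\in Z(\Sigma')$, then $z(k_1)=z(k_2)=-z(h)$ and $z(k_1)+z(k_2)=0$, so all three values vanish. ∎

**Proposition 5.2.** *For every pattern $\Sigma_0$ there is a sequence of moves whose limit $\Gamma$ is a forest with the following properties.*

- *The set $U$ is a Cantor set meeting every tree.*
- *The groupoid $G$ is minimal, has an invariant probability measure, and satisfies $\mathsf S(G)=\mathsf A(G)$.*
- *The inclusion $P(\Sigma_0)\subset P(\Gamma)$ is good, and $Z(\Gamma)=Z(\Sigma_0)$.*

*Proof.* A *circuit* of a pattern consists of distinct vertices $v_1,\dots,v_p$, with $p\ge1$, and distinct ports $a_i,b_i$ at $v_i$, such that $b_i$ is linked to $a_{i+1}$ cyclically. Each stage $\Sigma_n$ gives countably many tasks.

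1. For a port, apply Move 1 to each of its current lifts.
2. For a circuit, apply Move 2 once. Take $V_i$ to be the set of all current lifts of $v_i$, and choose the ports over $a_i$ and $b_i$.
3. For vertices $v,w$, use Move 3 to connect each current lift of $v$ to some lift of $w$.
4. For a vertex, apply Move 4 to each of its current lifts.

Each task can be done at any later stage by finitely many moves. (In task 1, distinct lifts lie at distinct vertices, so resolving one does not multiply the others.) A diagonal enumeration therefore carries out every task of every stage.

Task 1 gives (R). A simple closed path in $\Gamma$ would project to a circuit of $\Sigma_n$ for large $n$. At the stage where task 2 is done for that circuit, the path would have copy indices $\epsilon_1=\dots=\epsilon_p\ne\epsilon_1$. Thus $\Gamma$ is a forest.

By task 3, each point of $X$ has a neighbour in each cylinder. So $U$ meets every tree and $G$ is minimal.

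By task 4, every compact open set is the disjoint union of two compact open sets related by a bisection. In particular $U$ has no isolated points. A transposition of sets $A=A_1\sqcup A_2$ and $\gamma A$ is then an even permutation of the four equivalent sets $A_1,A_2,\gamma A_1,\gamma A_2$. So it lies in $\mathsf A(G)$.

The remaining assertions follow from Lemma 4.1 and Proposition 5.1. ∎

## 6. Nets and the proof of Theorem A

A **net** $\mathcal N$ has countable sets $V$ of *places* and $T$ of *transitions*, matrices $L,R:V\times T\to\mathbb N$, and a finitely supported nonzero marking $u:V\to\mathbb N$. All rows and columns of $L$ and $R$ have finite support, and the columns $L_\rho,R_\rho$ are nonzero. The places carry positive weights $\mu$ with $\mu\cdot L_\rho=\mu\cdot R_\rho$ for every $\rho\in T$.

Its **box poset** $B(\mathcal N)$ consists of the boxes $[y,x]$, where $y\le x$ are finitely supported integer functions on $T$ with
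$$Lx-Ry\le u.$$
It is ordered by inclusion and is closed under passing to sub-boxes. We identify a point $z$ with the box $[z,z]$. The group $Z(\mathcal N)=\ker(L-R)$ acts by translation. Thus a net is a system of inequalities, one for each place.

If $u\le1$, the net defines a pattern $\Sigma$ with vertex set $V$. Give $v$ exactly $L(v,\rho)$ positive and $R(v,\rho)$ negative ports of type $\rho$. Link all ports of the same type and opposite sign. A link of type $\rho$ between ports at $v$ and $w$ has weight $\mu(v)\mu(w)/(\mu\cdot L_\rho)$.

For $g\in P(\Sigma)$, let
$$x(\rho)=\min_{h\text{ positive of type }\rho}g(h),\qquad -y(\rho)=\min_{k\text{ negative of type }\rho}g(k).\tag{4}$$
Lowering $g$ to these minima retracts $P(\Sigma)$ onto a copy of $B(\mathcal N)$. So $P(\Sigma)\simeq B(\mathcal N)$, and this equivalence identifies $Z(\Sigma)$ with $Z(\mathcal N)$.

**Lemma 6.1.** *For every countable connected CW complex $Y$ there is a net with $u\le1$, $Z(\mathcal N)=0$ and $|B(\mathcal N)_0|\simeq Y$. If $Y$ is finite, the net can be taken finite, with rational weights.*

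*Proof.* A countable CW complex is homotopy equivalent to a locally finite simplicial complex [Wh, Theorem 13], and a finite one to a finite simplicial complex. After barycentric subdivision, we may assume that $Y$ is a locally finite flag complex.

Let $T$ be its vertex set, and write $\sim$ for adjacency. Impose the inequalities

- (a) $x(v)\le1$;
- (b) $-y(v)\le0$;
- (c) $x(v)+x(w)\le1$ whenever $v,w$ are at distance exactly $2$;
- (d) $x(v)-y(v)-\sum_{w\sim v}y(w)\le0$.

By (a) and (b), a solution has the form $[1_\alpha,1_\beta]$ for finite sets $\alpha\subset\beta$. By (c), each component of the graph induced on $\beta$ is a clique. By (d), each of these components meets $\alpha$.

A sub-box is a pair $(\alpha',\beta')$ with $\alpha\subset\alpha'\subset\beta'\subset\beta$. So $\beta'$ has the same number of components as $\beta$. The solutions for which this number is one therefore form a union of components of the solution poset. They are
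$$J=\{(\alpha,\beta):\emptyset\neq\alpha\subset\beta,\ \beta\text{ a simplex of }Y\}.$$
The map $(\alpha,\beta)\mapsto\beta$ to the face poset of $Y$ is a homotopy equivalence by the fibre lemma. Indeed, the preimage of the faces of $\beta_0$ is contracted by $(\alpha,\beta)\le(\alpha,\beta_0)\ge(\beta_0,\beta_0)$. Hence $|J|\simeq Y$.

Fix a vertex $v_0$, and translate so that the solution $1_{\{v_0\}}$ becomes $0$. All right-hand sides then lie in $\{0,1\}$. Also $\ker(L-R)=0$, by (a).

Give the places of types (c) and (d) positive rational weights so small that $\sum_p\mu(p)\sum_v(L(p,v)+R(p,v))<\infty$. For each $v$, its place (a) occurs only in $L_v$, and its place (b) occurs only in $R_v$. So their weights can be chosen to balance the transition $v$, with finite total weight. This finishes the proof when $Y$ is finite.

If $Y$ is infinite, there are infinitely many marked places $p_1,p_2,\dots$, which is not allowed. Unmark them. Add places $q_0,q_1,\dots$ of weights $\mu(q_n)=\sum_{i>n}\mu(p_i)$, and mark only $q_0$. Add transitions $\tau_n$, for $n\ge1$, with
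$$L_{\tau_n}=q_{n-1},\qquad R_{\tau_n}=q_n+p_n.$$
The new inequalities say that
$$1\ge x(\tau_1)\ge y(\tau_1)\ge x(\tau_2)\ge y(\tau_2)\ge\cdots,$$
and the old right-hand side $1$ at $p_n$ is replaced by $y(\tau_n)$. The kernel is still zero.

The displayed sequence consists of some number $c$ of ones followed by zeros. Under inclusion of boxes, the values $c=0,1,2,\dots$ form the face poset of a ray. The new box poset is $\{(b,c):b\in B^{(c)}\}$, where the subposets $B^{(c)}$ increase to the old solution poset $B$.

The maps $(b,c)\mapsto(b,\max(c,k))$ preserve order, and consecutive ones are comparable. So, for every large $k$, a finite subposet can be homotoped into $B^{(k)}\times\{k\}$ without changing its projection to $B$. Every finite subposet of $B$ lies in some $B^{(k)}$. Hence the projection to $B$ is a homotopy equivalence. ∎

**Proof of Theorem A.** Take the net of Lemma 6.1. Add $d$ transitions $\lambda_i$, each with its own unmarked place imposing $x(\lambda_i)-y(\lambda_i)\le0$. This multiplies the box poset by the *discrete* set $\bigoplus_d\mathbb Z$, which is also the new kernel. The component of $0$ is unchanged, and it meets the kernel only in $0$.

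Apply Proposition 5.2 to the associated pattern. A good embedding is injective on components, so
$$|P(\Gamma)_0|\simeq Y,\qquad Z(\Gamma)\cong\textstyle\bigoplus_d\mathbb Z,\qquad\Lambda=0 .$$
Propositions 3.1 and 5.2 give all the assertions. ∎

## 7. Free actions of free groups

Move 3 introduces new generators. For finitely generated groups we need another way to obtain minimality.

Fix a basis of $\mathbb F_n$ with a distinguished element $c$. A **labelled pattern** is a finite pattern with rational weights and $u\equiv1$ such that:

- the ports at $v$ are $(v,s^+)$ and $(v,s^-)$, for $s$ in the basis;
- each link joins some $(v,s^+)$ to some $(w,s^-)$;
- the directed graph $D$ on $V$ formed by the $c$-links is strongly connected.

A limit of labelled patterns satisfying (R) is the Schreier graph of an action of $\mathbb F_n$ on the compact space $X=U$. If it is a forest, the action is free and $G$ is its transformation groupoid.

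Let $\bar P$ and $\bar Z$ be the images of $P$ and $Z$ under forgetting the values at the $c$-ports. Order $\bar P$ pointwise. For a function $g$ on the remaining ports, put
$$s_g(v)=1-\sum_{o(h)=v}g(h).$$
Write $s_g(W)$ for the sum of $s_g$ along a closed walk $W$ in $D$. Then
$$g\in\bar P(\Sigma)\iff g\text{ satisfies its link inequalities and }s_g(W)\ge0\text{ for all }W.\tag{5}$$
Indeed, we must find integers with $x(v)\le y(v)+s_g(v)$, and with $y(w)\le x(v)$ for each edge $v\to w$. Such a system is solvable, by shortest paths, exactly when it has no negative cycle.

**Lemma 7.1.** *Moves 1 and 2 preserve labelled patterns. For these moves, $\bar P(\Sigma)\subset\bar P(\Sigma')$ is good and $\bar Z(\Sigma')=\bar Z(\Sigma)$.*

*Proof.* The weights form a positive circulation on the new graph $D'$, so each of its components is strongly connected. Fix a component. The function equal to $\pm1$ on its $c^\pm$-ports, and zero elsewhere, lies in $Z(\Sigma')=Z(\Sigma)$. So the component is a union of fibres. Every edge of $D$ lifts, so the component is all of $D'$.

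In the homotopies of Proposition 5.1 for these two moves, the new values over a port depend only, and monotonically, on the old values over that port. The homotopies therefore descend to $\bar P$. ∎

**Move 5.** Choose a closed walk $W$ in $D$, based at a vertex $v_0$, that visits every vertex. For $g\in\bar P(\Sigma)$, extend $g$ to an element of $P(\Sigma)$. Then $s_g(W)$ is the sum of the slacks in the vertex and link inequalities along $W$. By (3), there is an integer $K\ge1$ with $s_g(W)<K$ for all $g\in\bar P(\Sigma)$.

For each simple directed cycle $\tau$ of $D$, let $W_\tau$ be $W$ with $K$ turns around $\tau$ inserted. For small rational $\varepsilon>0$, the circulation $\mu-\varepsilon\sum_\tau[W_\tau]$ on $D$ is positive and rational. By Euler's theorem, it is a positive multiple of a closed walk based at $v_0$ that uses every edge. Add this walk to the $W_\tau$. We obtain closed walks $W_i$ at $v_0$, each visiting every vertex, with $\mu=\sum_i\lambda_i[W_i]$ on the $c$-links for some rational $\lambda_i>0$.

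The vertices of $\Sigma'$ are the positions in these walks. A position in $W_i$ has weight $\lambda_i$. The links are as follows.

- A $c$-link of weight $\lambda_i$ joins consecutive positions of $W_i$.
- A $c$-link of weight $\lambda_i\lambda_j/\sum_k\lambda_k$ joins the last position of $W_i$ to the first position of $W_j$, for all $i,j$.
- Every link $l$ with another label has all possible lifts. If $l$ joins $v$ to $w$, its lift joining $v'$ to $w'$ has weight $\mu(l)\mu(v')\mu(w')/(\mu(v)\mu(w))$.

This is a splitting, and $\Sigma'$ is a labelled pattern. In any limit, each $c$-orbit runs through entire walks $W_i$. So it meets $[v]$ for every vertex $v$ of $\Sigma$.

**Lemma 7.2.** *For Move 5, $\bar P(\Sigma)\subset\bar P(\Sigma')$ is good and $\bar Z(\Sigma')=\bar Z(\Sigma)$.*

*Proof.* The closed walks of $D'$ are concatenations of the $W_i$. Let $Q\supset\bar P(\Sigma)$ be the poset of functions on the non-$c$ ports of $\Sigma$ that satisfy the link inequalities and have $s_g(W_i)\ge0$ for all $i$. By (5), lowering values to their fibrewise minima retracts $\bar P(\Sigma')$ onto $Q$. It remains to show that $\bar P(\Sigma)$ is a union of components of $Q$.

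Let $g\in\bar P(\Sigma)$ and $g'\in Q$ be comparable. If $g'\le g$, then $g'\in\bar P(\Sigma)$ by (5). Suppose that $g'\ge g$ and $g'\notin\bar P(\Sigma)$. Then $s_{g'}(\tau)\le-1$ for some simple cycle $\tau$. So $s_{g'}(W_\tau)\le s_g(W)-K<0$, a contradiction.

An element $z\in\bar Z(\Sigma')$ is constant on fibres, since the lifts of a non-$c$ port have a common neighbour. View it on $\Sigma$, and put $\delta(v)=\sum_{o(h)=v}z(h)$. The sum of $\delta$ along each $W_\tau$ vanishes, so $\delta(W)+K\delta(\tau)=0$. Thus $\delta(\tau)$ is independent of $\tau$.

The walk $W$ is a sum of $j\ge1$ simple cycles, so $(j+K)\delta(\tau)=0$. Hence $\delta$ sums to zero along all closed walks. As $D$ is strongly connected, integrating $\delta$ along walks extends $z$ to an element of $Z(\Sigma)$. ∎

Call a finite net with rational weights **$k$-regular** if $u\ge1$ and its transitions are partitioned into $k$ classes such that, in each class,
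$$\sum_\rho L_\rho=\sum_\rho R_\rho=u.$$

**Proposition 7.3.** *Let $\mathcal N$ be a $k$-regular net, $k\ge1$. There is a free minimal Cantor action of $\mathbb F_{k+1}$, preserving a probability measure, with the following properties.*

1. *There are maps*
$$|B(\mathcal N)_0|\to|P(\Gamma)_0|\to|P(\Gamma)_0|/\Lambda\to|B(\mathcal N)|/Z(\mathcal N),$$
*the middle one being the projection, whose composite is homotopic to the natural map.*
2. *If the index map is surjective, then $Z(\mathcal N)\subset B(\mathcal N)_0$.*

*Proof.* **The initial pattern.** Replace each place $p$ by a *tower* of $u(p)$ vertices, each of weight $\mu(p)$. Join consecutive vertices of the tower by $c$-links of weight $\mu(p)$. Join the top of each tower $p$ to the bottom of each tower $q$ by a $c$-link of weight $\mu(p)\mu(q)/\sum_{p'}\mu(p')$.

Assign the $k$ classes of transitions to the other $k$ generators. Form ports, links and weights from the transitions as in §6. Each class gives $p$ exactly $u(p)$ ports of each sign. Distribute them so that each vertex of the tower receives one of each sign. This defines a labelled pattern $\Sigma_0$.

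Closed $c$-walks are concatenations of towers. By (5), formula (4) defines an order-preserving map $\kappa:\bar P(\Sigma_0)\to B(\mathcal N)$. It identifies $\bar Z(\Sigma_0)$ with $Z(\mathcal N)$ and is equivariant.

**A lift of the box poset.** Let $P^\flat\subset P(\Sigma_0)$ consist of the functions that

- are constant on the positive ports, and on the negative ports, of each transition; and
- vanish at the top $c^+$-port and the bottom $c^-$-port of each tower.

We claim that $P^\flat\to B(\mathcal N)$ is a homotopy equivalence. The preimage of $B(\mathcal N)_{\ge b}$ retracts onto the fibre over $b$, by lowering the non-$c$ values to those prescribed by $b$.

In that fibre, list the variables $-g(v,c^-),\,g(v,c^+)$ in order up each tower. They form a system as in the sweep, with both end values equal to zero. It is solvable, because the sum of $s_g$ over the tower $p$ is $(u-Lx+Ry)(p)\ge0$. Sweeping to a fixed solution, one tower at a time, contracts the fibre. The fibre lemma proves the claim.

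**The limit.** Carry out tasks 1 and 2 from the proof of Proposition 5.2, and insert Move 5 infinitely often between tasks. The limit is a free action in which $c$ acts minimally. So $X$ is a Cantor set. It carries an invariant probability measure by Lemma 4.1.

By Lemmas 7.1 and 7.2, the inclusion $\bar P(\Sigma_0)\subset\bar P(\Gamma)$ is good and $\bar Z(\Gamma)=\bar Z(\Sigma_0)$. Call this group $\bar Z$. It acts freely on both spaces. Hence $|\bar P(\Sigma_0)|/\bar Z$ is mapped by a homotopy equivalence onto a union $C$ of components of $|\bar P(\Gamma)|/\bar Z$.

The first map in assertion 1 comes from a homotopy inverse of $P^\flat\to B(\mathcal N)$. The last map is
$$|P(\Gamma)_0|/\Lambda\to C\simeq|\bar P(\Sigma_0)|/\bar Z\xrightarrow{\ \kappa\ }|B(\mathcal N)|/Z(\mathcal N).$$
By construction, the composite is homotopic to the natural map.

If the index map is surjective, then $Z(\Gamma)\subset P(\Gamma)_0$ by Proposition 3.1. So $\bar Z\subset\bar P(\Gamma)_0$. Goodness gives $\bar Z\subset\bar P(\Sigma_0)_0$, and applying $\kappa$ proves assertion 2. ∎

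A $k$-regular net becomes $(k+1)$-regular if we add a transition with $L_\rho=R_\rho=u$. Forgetting the new coordinate retracts the new box poset onto the old one, compatibly with the kernels. So it suffices to construct a suitable $1$-regular net for Theorem B(1), and a suitable $2$-regular net for Theorem B(2).

**Proof of Theorem B(1).** Let $\mathcal N$ be the finite net of Lemma 6.1. Write $u_0$ for its marking, $J=B(\mathcal N)_0$, and $\mathbf 1$ for the sum of its places.

Form $\mathcal N'$ by adding a place $w$ of weight $\mu\cdot\mathbf 1$ and a transition $\beta$ with
$$L_\beta=u_0+w,\qquad R_\beta=u_0+\mathbf 1 .$$
Give it the marking $u_0+2jw$, where $j$ is a large integer. Then $J\subset B(\mathcal N')$.

We claim that if $b\in J$ is comparable with some $b'\in B(\mathcal N')\setminus J$, then $b=0$. Indeed, $b'$ must contain $b$ and extend in the $\beta$-direction. So $\beta$ contributes at least $u_0$ to the inequalities at the old places. Every integer point $f$ of $b$ therefore satisfies $(L-R)f\le0$. The weights force $(L-R)f=0$, and hence $f=0$.

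The translates of $J$ under $Z(\mathcal N')$ are disjoint, because $Z(\mathcal N)=0$. Send $b+z$ to $b$ for $b\in J$ and $z\in Z(\mathcal N')$, and send every other box to $0$. By the claim, this is an order-preserving, $Z(\mathcal N')$-invariant retraction $B(\mathcal N')\to J$.

The unit segments from $0$ to $j$ along the $\beta$-axis lie in $B(\mathcal N')$. Move the origin to the point $j$ on that axis. This keeps $J$ in the component of the origin, and changes the marking to $u=u_0+j(\mathbf 1+w)$.

Put $\ell=\sum_\rho L_\rho$ and $r=\sum_\rho R_\rho$, summing over the transitions of $\mathcal N'$. Choose $j\ge1$ so that $u\ge\ell+r$. Add a transition $\omega$ with $L_\omega=u-\ell$ and $R_\omega=u-r$. The resulting net $\mathcal N''$ is $1$-regular.

For a box $[y,x]\in B(\mathcal N'')$ and $\rho\neq\omega$, put
$$x'(\rho)=x(\rho)-y(\omega),\qquad y'(\rho)=y(\rho)-x(\omega).$$
Using the matrices of the respective nets, we get
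$$Lx'-Ry'=Lx-Ry-(u-\ell-r)\big(x(\omega)-y(\omega)\big)\le u .$$
This defines an order-preserving retraction $B(\mathcal N'')\to B(\mathcal N')$, compatible with translation by the kernels.

We have obtained a $Z(\mathcal N'')$-invariant retraction of $B(\mathcal N'')$ onto $J\subset B(\mathcal N'')_0$. Proposition 7.3 now gives maps
$$Y\to|P(\Gamma)_0|\to|P(\Gamma)_0|/\Lambda\to Y$$
whose composite is homotopic to the identity. Apply $\pi_1$ and rational homology, and use Proposition 3.1. ∎

**Proof of Theorem B(2).** Take two classes of transitions, $a_0,a_1,a_2$ and $b_0,b_1,b_2$. Define $z(a_i)=z(b_i)=i$.

The places are the pairs $(\lambda,\lambda')$ of vectors in $\mathbb N^6$ such that each vector has sum $2$ on each class and $\lambda\cdot z=\lambda'\cdot z$. The inequality at this place is
$$\lambda\cdot x-\lambda'\cdot y\le2 .$$
The set of places is symmetric in $\lambda$ and $\lambda'$, so constant weights are balanced. This is a $2$-regular net $\mathcal N$ with $z\in Z(\mathcal N)$.

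Call an integer point *flat* if it is constant on one class and takes at most two consecutive values on the other. Then $0$ is flat and $z$ is not. Integer points in one component of $B(\mathcal N)$ are joined by unit segments lying in $B(\mathcal N)$. So it suffices to show that such a segment with one flat endpoint $f$ has a flat other endpoint $f'$.

This is clear if $f$ is constant on both classes. By symmetry, we may otherwise assume that $f$ is constant on the $b_i$ and not on the $a_i$.

Suppose that the segment has an $a$-direction. The places $(2a_i+2b_j,\ 2a_j+2b_i)$ give $f'(a_i)-f'(a_j)\le1$ for all $i,j$. So $f'$ is flat.

Suppose that it has direction $\pm b_t$. Choose $i,j$ with $|i-j|=1$ and $f(a_i)=f(a_j)+1$. According to the sign, consider the place
$$(2a_i+b_t+b_{2-t},\ 2a_j+2b_{1+i-j})\qquad\text{or}\qquad(2a_i+2b_{1-i+j},\ 2a_j+b_t+b_{2-t}).$$
The left-hand side of its inequality is at least $3$ on the segment, which is impossible.

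Thus $z\notin B(\mathcal N)_0$. By Proposition 7.3, the index map is not surjective. ∎
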